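# Optimal rates and Gaussian fluctuations in nondivergence-form homogenization without ellipticity moments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $A(x/\varepsilon):D^2u_\varepsilon=g$ for a stationary, pointwise positive definite field $A$ with finite range of dependence. We assume no product structure and no moment of the smallest eigenvalue. For the trace-normalized operator we prove the optimal Dirichlet error $O(\varepsilon)$ in every dimension $d\ge2$, optimal corrector bounds, and a central limit theorem for the invariant density. For the original operator with a source term, only the tail of $1/\operatorname{tr}A$ matters. Its critical moment exponent is $d/2$, and we find the sharp rate above this threshold.

## 1. Introduction

### 1.1 Setting

Let $d\ge2$ and let $A$ be a random field of symmetric matrices on $\mathbb R^d$. Let $\mathcal F(V)$ be the $\sigma$-algebra generated by $A|_V$. We assume only the following.

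- **(A1)** Almost surely, $A$ is locally Hölder continuous and positive definite at every point.
- **(A2)** The law of $A$ is invariant under the translations $\omega\mapsto\omega^z$, $z\in\mathbb Z^d$.
- **(A3)** For some $\ell<\infty$, $\mathcal F(V)$ and $\mathcal F(V')$ are independent whenever $\operatorname{dist}(V,V')>\ell$.

Put
$$h=1/\operatorname{tr}A,\qquad a=hA,\qquad \mathcal L=a:D^2,\qquad Q_z=z+[-\tfrac12,\tfrac12]^d .$$
A random field $F$ is *stationary* if $F(x+z,\omega)=F(x,\omega^z)$ for $z\in\mathbb Z^d$; we then write $\langle F\rangle=\mathbb E\int_{Q_0}F$. It is *$r$-local* if each $F(x)$ is $\mathcal F(B_r(x))$-measurable. A *source* is a bounded stationary field that is $r$-local for some $r$. The norm $\|\cdot\|_{L^q}$ refers to the probability space.

In Section 6 we construct the invariant density: a stationary $m\ge0$ with $\langle m\rangle=1$ and $\partial_i\partial_j(a_{ij}m)=0$, such that $\int_{Q_0}m$ has all moments. Write $\bar f=\langle mf\rangle$. The matrix $\bar a$ is positive definite. When $\bar h<\infty$, put $\bar A=\bar a/\bar h$.

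### 1.2 Results

**Theorem 1 (Dirichlet problem).** Let $U$ be a bounded Lipschitz domain, $0<\eta\le1$, and $\|u\|_{C^{2,\eta}(\mathbb R^d)}\le1$. For $0<\varepsilon\le1$ let
$$A(x/\varepsilon):D^2u_\varepsilon=g\ \text{ in }U,\qquad u_\varepsilon=u\ \text{ on }\partial U .$$

(a) Suppose either that $g=\bar a:D^2u=0$ in $U$, or that $h$ is bounded and $g=\bar A:D^2u$. Then, for every $q<\infty$,
$$\big\|\sup_U|u_\varepsilon-u|\big\|_{L^q}\le C\varepsilon^\eta .$$

(b) Suppose $\mathbb E\sup_{Q_0}h^p<\infty$ for some $p>d/2$. Then $\bar h<\infty$. If $g=\bar A:D^2u$, then
$$\mathbb P\big(\sup_U|u_\varepsilon-u|>\varepsilon^s\big)\le C\varepsilon^\gamma$$
whenever $0<s<\min\{\eta,\,2-d/p\}$ and $\gamma<p(2-s)-d$.

For a Schwartz function $\psi$, write $\psi_R=R^{-d}\psi(\cdot/R)$. Let $\Pi_{ij}$ be the Fourier multiplier $\xi_i\xi_j/(\xi\cdot\bar a\xi)$.

**Theorem 2 (invariant density).** For every source $f$, Schwartz $\psi$, $q<\infty$ and $R\ge1$,
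$$\Big\|\int\psi_R\,(mf-\bar f)\Big\|_{L^q}\le CR^{-d/2}.$$
Moreover, there is a centered Gaussian family $\mathcal W_f(\psi)$, indexed by scalar sources $f$ and $\psi\in L^2(\mathbb R^d)$, with white-noise covariance $\Sigma(f,f')\int\psi\psi'$, such that
$$R^{d/2}\!\int\psi_R\,m(f-\bar f)\Rightarrow\mathcal W_f(\psi),\qquad R^{d/2}\!\int\psi_R\,(m-1)\Rightarrow-\sum_{i,j}\mathcal W_{a_{ij}}(\Pi_{ij}\psi).$$
The convergence is joint for finitely many $f$ and Schwartz $\psi$. The form $\Sigma$ may be degenerate.

The invariant density of $A:D^2$ itself is $mh/\bar h$. Theorem 2 covers it when $h$ is bounded.

**Theorem 3 (correctors).** Let $f$ be a source and $L\ge2$. The bounded solution of $L^{-2}\phi^L-\mathcal L\phi^L=f-\bar f$ satisfies, for every $q<\infty$,
$$\big\|\sup_{Q_0}|\phi^L|\big\|_{L^q}\le C\begin{cases}L^{2-d/2},&d=2,3,\\ (\log L)^{1/2},&d=4,\\ 1,&d\ge5.\end{cases}$$
For $d\ge5$, the equation $-\mathcal L\phi=f-\bar f$ has a stationary solution with all moments.

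**Proposition 4 (sharpness).** Let $d\ge2$.

(a) There are a smooth, uniformly elliptic $A$ and a smooth $u$ for which the error in Theorem 1(a) is not $o(\varepsilon)$ in probability.

(b) The exponents $2-d/p$ and $p(2-s)-d$ in Theorem 1(b) cannot be increased. For every $p<d/2$ there is an example with $\mathbb E\sup_{Q_0}h^p<\infty$ and $g=1$ in which $\sup_U|u_\varepsilon|\to\infty$ in probability.

(c) The rates in Theorems 2 and 3 are attained.

### 1.3 Previous results and what is new

*Uniform ellipticity and finite range.* Armstrong and Smart [AS1] proved an algebraic rate with a small exponent. Armstrong, Fehrman and Lin [AFL] did the same for the invariant density. They left the optimal rates to a future renormalization theory, a problem also raised in [AL].

*Uniform ellipticity and a product structure.* Here the Efron–Stein inequality is available.

- Armstrong and Lin [AL] proved the bounds of Theorem 3, with an extra logarithm for $d=2$.
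- For i.i.d. lattice environments, Guo and Tran [GT] obtained the Dirichlet error $\varepsilon$ for $d\ge3$ and $\varepsilon|\log\varepsilon|^{2+}$ for $d=2$, where they left the optimal rate open. They also obtained $R^{-d/2}\log R$ for ball averages of $m$.
- Guo, Sprekeler and Tran [GST] used reflection symmetry to get faster rates in the i.i.d. case for $d\ge3$. They state that $O(\varepsilon)$ is expected to be optimal under finite range of dependence.

*Degenerate ellipticity.* Armstrong and Smart [AS2] proved qualitative homogenization when $\mathbb E\sup_{B_1}\lambda_{\min}(A)^{-d}<\infty$. They showed that the exponent $d$ is sharp for nonlinear equations. Under the same moment and finite range, Huang and Ma [HM] proved algebraic rates with small, unspecified exponents. For i.i.d. lattice walks without moment assumptions, invariance principles [GZ, BD] and a Harnack inequality [BCDG] are known.

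Theorems 1(a), 2 and 3 give the optimal rates under finite range alone, which is new even for uniformly elliptic coefficients. They also remove the ellipticity moment entirely. To our knowledge, the central limit theorem and the logarithm-free Dirichlet rate for $d=2$ are new even in the product setting. Under the hypotheses of [HM], Theorem 1(b) applies with $p=d$. It gives every cell exponent below $1$, and no exponent above $1$ holds in general.

Our constants depend on the law in a non-explicit way. We obtain all polynomial moments, whereas [AL, GT] obtain stretched-exponential moments under their stronger hypotheses. We do not treat the endpoint $p=d/2$ or nonlinear equations.

### 1.4 Method

We follow a source through a product of resolvents at dyadic scales. Each resolvent smooths its argument, so the next one can be replaced by its homogenized version with a small *relative* error. The homogenized resolvent then averages independent regions at the central-limit rate.

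This strategy is inspired by the divergence-form theories of Gloria and Otto [GO] and Armstrong, Kuusi and Mourrat [AKM]. Trace normalization and the passage through degenerate clusters follow [HM]; see also [GZ]. The sliding-paraboloid argument follows [Sa, AS2].

## 2. Preliminaries

Constants $C,c$ may depend on the law, the fixed data, and exponents such as $q$. The exponents $\alpha,\beta$ below depend only on the law. Unless stated otherwise, $2d\le q<\infty$. Events indexed by $R$ have *overwhelming probability* if they fail with probability $O(R^{-s})$ for every $s$.

For a random field $F$, set
$$\|F\|_{q,r}=\sup_x\big\|\sup_{B_r(x)}|F|\big\|_{L^q},\qquad \|F\|_q=\|F\|_{q,1}.$$
Then $\|F\|_{q,R}\le C(R/r)^{d/q}\|F\|_{q,r}$ for $R\ge r$. Convolution with a deterministic kernel $K$ increases these norms by at most the factor $\int|K|$. Call $F$ *tame* if $\|F\|_q<\infty$ for all $q$. Tame fields almost surely grow at most polynomially. We fix a smooth mollifier $\chi$ supported in $B_{1/2}$.

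**The diffusion.** The matrix $a$ is bounded, continuous and positive definite. Hence $\mathcal L$ generates a unique strong Markov diffusion $X$, depending measurably on $a$ [SV]. Write $\mathbf P_x,\mathbf E_x$ for its law and $\tau_V$ for the exit time from $V$. The law up to $\tau_V$ depends only on $a|_V$. Both $X_t$ and $|X_t|^2-2t$ are martingales, so $\mathbf E_x\tau_{B_r(y)}=(r^2-|x-y|^2)/2$. Put
$$G_VF(x)=\mathbf E_x\int_0^{\tau_V}F(X_t)\,dt .$$

"Harmonic" means $\mathcal Lu=0$. Each realization is uniformly elliptic on compact sets, so the classical local theory [GiT] applies qualitatively. The only quantitative input from that theory is the Krylov–Safonov Harnack inequality: if $a\ge\kappa I$ on $B_{2r}$ and $u\ge0$ is harmonic there, then $\sup_{B_r}u\le C(d,\kappa)\inf_{B_r}u$.

**Resolvents.** For $n\ge0$ let $S_n=(1-4^n\mathcal L)^{-1}$. For $-1\le k\le n$ let
$$T_{k,n}=S_{k+1}\cdots S_n,\qquad T_{n,n}=1,\qquad T_n=T_{-1,n}.$$
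These operators commute. We have $T_{k,n}F(x)=\mathbf E_xF(X_\theta)$, where $\theta=\sum_{j=k+1}^n4^j\mathsf e_j$ and the $\mathsf e_j$ are independent standard exponential variables.

Since $\prod_{i\ge1}(1-4^{-i})^{-1}\le2$, the density of $\theta$ is at most twice that of $4^n\mathsf e_n$. Together with the exponential martingale inequality, this gives, for $k<n$,
$$0\le T_{k,n}\le2S_n,\qquad \mathbf P_x\big(\sup_{t\le\theta}|X_t-x|\ge r\big)\le Ce^{-cr/2^n}.\tag{2.1}$$
The resolvent identity, telescoping, and Dynkin's formula give
$$S_n(1-S_k)=4^{k-n}(1-S_n)S_k,\qquad 1-T_j=\sum_{i=0}^j(1-S_i)T_{i-1},\tag{2.2}$$
$$G_V(F-S_nF)(x)=4^n\big(S_nF(x)-\mathbf E_xS_nF(X_{\tau_V})\big).\tag{2.3}$$

If $F$ is stationary and $r$-local, then $F'(x)=\mathbf E_x[F(X_\theta);\theta<\tau_{B_s(x)}]$ is stationary and $(r+s)$-local. By Cauchy–Schwarz,
$$|T_{k,n}F-F'|\le Ce^{-cs/2^n}(T_{k,n}|F|^2)^{1/2}.\tag{2.4}$$

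**Concentration.** If $Y_z$ is $\mathcal F(B_r(z))$-measurable, $r\ge1$ and $q\ge2$, then
$$\Big\|\sum_z(Y_z-\mathbb EY_z)\Big\|_{L^q}\le Cr^{d/2}\Big(\sum_z\|Y_z\|_{L^q}^2\Big)^{1/2}.\tag{2.5}$$
To see this, split $\mathbb Z^d$ into $Cr^d$ classes of independent variables, apply the Marcinkiewicz–Zygmund inequality in each class, and sum by Cauchy–Schwarz. For $r$-local $F$ and deterministic $K$ it follows that
$$\begin{aligned}\Big\|\int K(F-\mathbb EF)\Big\|_{L^q}&\le Cr^{d/2}\|K\|_{L^2(\mathbb R^d)}\|F\|_q,\\ \|K*(F-\mathbb EF)\|_q&\le Cr^{d/2}\|K\|_{H^1(\mathbb R^d)}\|F\|_q .\end{aligned}\tag{2.6}$$
The second bound follows from the first and the embedding $W^{1,q}(B_1)\subset L^\infty$.

## 3. Regularity without ellipticity moments

Put $\varrho=\sqrt d$. Call $z\in\mathbb Z^d$ *$\kappa$-good* if $a\ge\kappa I$ on $B_{5\varrho}(z)$. By (A1), this has probability tending to $1$ as $\kappa\to0$.

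Let $\mathcal C_z$ be the $\ell^\infty$-connected cluster of non-good sites containing $z$; it is empty if $z$ is good. There are at most $C^n$ connected sets of size $n$ containing $z$, and each contains $cn$ sites with independent states. We can therefore fix $\kappa$ so that
$$J_z=\varrho(|\mathcal C_z|+5)$$
has an exponential tail. The variable $J_z\mathbf 1_{J_z\le t}$ is $\mathcal F(B_{Ct}(z))$-measurable.

Let $v$ be continuous on a closed ball $D$. Call $p$ a *contact slope at $x$* if $v(y)\ge v(x)+p\cdot(y-x)$ on $D$.

**Lemma 3.1.** Let $p,p'$ be contact slopes at $x,x'\in Q_z$. Suppose $B_{J_z}(x)\subset D$, and let $\tau=\tau_{B_{J_z}(x)}$. Then
$$|p'-p|\le C\big(\mathbf E_xv(X_\tau)-v(x)\big).$$

*Proof.* Let $\varphi\ge0$ be convex on $\mathbb R^d$. Run $X$ from $x$ until it first lies in a cube with a good center, and call its position $Y$. Then $|Y-x|\le\varrho|\mathcal C_z|$ and $\mathbf E_xY=x$. Also $a\ge\kappa I$ on $B_{4\varrho}(Y)\subset B_{J_z}(x)$.

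The harmonic extension $w$ of $\varphi$ in $B_{4\varrho}(Y)$ dominates $\varphi$. Harnack's inequality gives $\varphi(Y+y)\le Cw(Y)$ for $|y|\le2\varrho$. By Jensen's inequality and the submartingale property of $\varphi(X_t)$,
$$\varphi(x+y)\le\mathbf E_x\varphi(Y+y)\le C\,\mathbf E_x\varphi(X_\tau)\qquad(|y|\le2\varrho).$$

Let $l,l'$ be the supporting affine functions at $x,x'$, and take $\varphi=(l'-l)_+$. Then $\varphi\le v-l$ on $D$. Since $l'(x')\ge l(x')$, we also have $\sup_{|y|\le2\varrho}\varphi(x+y)\ge\varrho|p'-p|$. Finally, $\mathbf E_xl(X_\tau)=v(x)$. ∎

Define
$$[F]_{R,x}=\Big(R^{-d}\sum_{Q_y\cap B_R(x)\ne\emptyset}\sup_{Q_y}|F|^{2d}\Big)^{1/(2d)}.$$

**Proposition 3.2.** For $q\ge d$ and $k<n$,
$$\|T_{k,n}F\|_{q,2^n}\le C\sup_{R\ge2^n,\,x}\big\|[F]_{R,x}\big\|_{L^{2q}}\le C\|F\|_{2q}.\tag{3.1}$$
If $V\subset B_{2^N}$ is open, then
$$4^{-N}\big\|\sup_V|G_VF|\big\|_{L^q}\le C\sum_{n=0}^N2^{-(N-n)(2-d/q)}\|T_{n-1}F\|_{2q}.\tag{3.2}$$

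*Proof.* For (3.1) we may assume $F\ge0$. Let $V=B_R(x_0)$ with $R\ge1$, and let $v=-G_VF$, extended by zero. Put
$$R'=R+\max\{J_z:Q_z\cap V\neq\emptyset\},\qquad D=\overline{B_{R'}(x_0)}.$$
Every $p$ with $|p|<\sup|v|/(2R')$ is a contact slope at a point of $V$. For $x\in Q_z\cap V$ and $\tau$ as in Lemma 3.1, the strong Markov property gives
$$\mathbf E_xv(X_\tau)-v(x)\le J_z^2\sup_{V\cap B_{2J_z}(z)}F .$$
Lemma 3.1 bounds the volume of the set of contact slopes of each cube. Summing over the cubes meeting $V$ gives
$$\Big(\frac{\sup|v|}{R'}\Big)^d\le C\sum_{Q_y\cap V\ne\emptyset}Z_y\sup_{Q_y}F^d,\qquad Z_y=\sum_zJ_z^{2d}\mathbf 1_{|y-z|\le3J_z}.$$
The $Z_y$ have all moments. By Cauchy–Schwarz,
$$\sup G_{B_R(x_0)}F\le\mathcal XR^2[F]_{R,x_0},$$
where every moment of $\mathcal X$ is bounded uniformly in $R$ and $x_0$.

Now cut the path at its successive displacements of length $2^n$. Each piece lasts at least $4^{n-1}$ with conditional probability at least $1/2$. Hence, for some $\vartheta<1$,
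$$\sup_{B_{2^n}(x_0)}S_nF\le4^{-n}\sum_{j\ge0}\vartheta^j\sup G_{B_{(j+2)2^n}(x_0)}F .$$
Hölder's inequality and (2.1) give (3.1).

For (3.2), write $F=T_NF+\sum_{n\le N}(1-S_n)T_{n-1}F$. By (2.3),
$$\sup_V|G_VF|\le C\sum_{n=0}^N4^n\sup_{B_{2^N}}|T_nF|.$$
Apply (3.1) to $T_nF=S_nT_{n-1}F$. ∎

**Proposition 3.3.** There are $c,\nu>0$ such that, for each $x_0$, the following hold with overwhelming probability in $R$, uniformly in $x_0$.

(i) For every unit vector $e$, $\mathbf E_{x_0}\big(e\cdot(X_{\tau_{B_R(x_0)}}-x_0)\big)^2\ge\nu R^2$.

(ii) Every bounded harmonic $u$ in $B_{8R}(x_0)$ satisfies $\operatorname{osc}_{B_R(x_0)}u\le(1-c)\operatorname{osc}_{B_{8R}(x_0)}u$.

*Proof.* **Step 1: a measure estimate.** Suppose $J_z\le r/2$ for all cubes meeting $B_{r/2}(y)$. Let $u\ge0$ be harmonic in $B_r(y)$ and continuous on its closure, with $u(y)\le1$. Put $v=u+16r^{-2}|\cdot-y|^2$.

Every $|p|\le4/r$ is a contact slope of $v$ at a point of $B_{r/2}(y)$ where $u\le3$. By Lemma 3.1, these slopes form a set of diameter at most $CJ_z^2/r^2$ for each cube $Q_z$. So the cubes containing such a point satisfy
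$$\sum J_z^{2d}\ge c_1r^d,\qquad c_1=c_1(d,\kappa)>0 .$$

Let $V_z=J_z^{2d}$ if $J_z>\Lambda$ or $z$ is not $\Lambda^{-1}$-good, and let $V_z=0$ otherwise. Fix $\Lambda$ so large that $\mathbb EV_z\le2^{-d-2}c_1$. Call $B_r(y)$ *regular* if
$$\max J_z\le r/2\quad\text{and}\quad\sum V_z\le c_1r^d/2,$$
both taken over the cubes meeting $B_{r/2}(y)$.

In a regular ball, at least $c_1r^d/(2\Lambda^{2d})$ of the contact cubes are $\Lambda^{-1}$-good. Harnack's inequality applies in each of them. Thus there are $M_0,\mu>0$ such that every nonnegative harmonic $u$ in a regular ball satisfies
$$|\{u\le M_0u(y)\}\cap B_r(y)|\ge\mu r^d.\tag{3.3}$$

Apply this to the harmonic extension $u$ of $(e\cdot(x-y))^2$. Since $u(x)\ge(e\cdot(x-y))^2$, the set in (3.3) lies in a slab of width $2\sqrt{M_0u(y)}$. Hence $u(y)\ge\nu r^2$. So the inequality in (i) holds in every regular ball.

**Step 2: propagation.** We claim that there are $\delta\in(0,1/2)$ and $M_1$ with the following property. If all balls $B_{\delta r}(y)$ with $y\in B_{2r}(x)$ are regular, and $u\ge0$ is harmonic in $B_{3r}(x)$, then
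$$\inf_{B_{r/2}(x)}u\le M_1\inf_{B_r(x)}u.\tag{3.4}$$

Rescale to $x=0$, $r=1$, and observe $X$ at its successive displacements of length $\delta$. In $B_2$, each increment $\Delta$ is centered and has covariance at least $\nu\delta^2I$. Let $\varphi(y)=e^{-\lambda|y|^2}$ with $\lambda=4/\nu$. For $1/2\le|y|<2$, Taylor's formula gives
$$\mathbf E\varphi(y+\Delta)-\varphi(y)\ge\delta^2\varphi(y)(\lambda^2\nu/2-\lambda)-C\delta^3\ge0$$
if $\delta$ is small. By optional stopping, the chain started in $B_1$ enters $\overline{B_{1/2}}$ before leaving $B_2$ with probability at least $e^{-\lambda}-e^{-4\lambda}$. Since $u$ is a nonnegative martingale along the chain, (3.4) follows.

**Step 3: most points are good at all scales.** Let $\mathcal A_{z,r}$ be the event that

- $J_y\le\sqrt r$ for all sites $y\in B_{5r}(z)$, and
- every ball $B_s(y)$ with $y\in B_{3r}(z)$ and $\delta r/2\le s\le r$ is regular.

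For large $r$, this event is $\mathcal F(B_{Cr}(z))$-measurable.

It also has overwhelming probability in $r$. Indeed, the cubes meeting $B_{s/2}(y)$ lie in a lattice box with at most $(2s)^d$ sites, and only polynomially many boxes occur. The sum of $V_y\mathbf 1_{J_y\le\sqrt r}$ over such a box has mean at most $c_1s^d/4$. By (2.5), its fluctuation is $O(r^{3d/4})$ in every $L^q$. A union bound proves the assertion, and with it (i).

Call a site $z$, and each point of $Q_z$, *fine* if $a\ge\kappa_1I$ on $B_{4r_1}(z)$ and $\mathcal A_{z,r}$ holds for all dyadic $r\ge r_1$. Choose $r_1$ large and then $\kappa_1$ small, so that a site is fine with probability at least $7/8$.

With overwhelming probability, fine points fill at least $3/4$ of $B_R(x_0)$. The conditions with $r\ge\sqrt R$ hold at all relevant sites by a union bound. The remaining conditions are $C\sqrt R$-local, so (2.5) applies to them. We work on this event.

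**Step 4: covering.** Let $u\ge0$ be harmonic in $B_{8R}(x_0)$, with $\inf_{B_R(x_0)}u\le1$. For a large constant $M$, put
$$E_k=\{u\le M^k\}\cap\overline{B_{3R}(x_0)}.$$
Let $x\in B_R(x_0)\setminus E_k$ be fine, and let $r=\operatorname{dist}(x,E_k)\le2R$. Then
$$|B_r(x)\cap(E_{k+1}\setminus E_k)|\ge c|B_r|.$$
For $r\le r_1$ this is Harnack's inequality. For $r>r_1$, (3.4) gives $y\in\overline{B_{r/2}(x)}$ with $u(y)\le M_1M^k$, and we apply (3.3) in $B_{r/2}(y)$.

By Vitali's covering lemma, the fine points of $B_R(x_0)\setminus E_k$ have measure at most $C|E_{k+1}\setminus E_k|$. This measure is nonincreasing in $k$, so summing shows that it is at most $CR^d/k$. Hence, for a fixed $k_0$, we have $u\le M^{k_0}$ on more than half of $B_R(x_0)$.

Now let $u$ be as in (ii). Apply this conclusion to multiples of $u-\inf u$ and of $\sup u-u$. The two resulting sets have a common point, so
$$\operatorname{osc}_{B_{8R}(x_0)}u\le M^{k_0}\big(\operatorname{osc}_{B_{8R}(x_0)}u-\operatorname{osc}_{B_R(x_0)}u\big).$$
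This is (ii). ∎

**Corollary 3.4.** There is $\beta\in(0,1]$ such that, for $n\ge k+2$, $2^{n/2}\le r\le2^n$ and all $x$,
$$\big\|\operatorname{osc}_{B_r(x)}T_{k,n}F\big\|_{L^q}\le C(r2^{-n})^\beta\|F\|_{4q}.\tag{3.5}$$

*Proof.* Let $v=T_{k,n}F$ and $Z=\sup_{B_{2^n}(x)}(|v|+|T_{k,n-1}F|)$. By (3.1), $\|Z\|_{L^{2q}}\le C\|F\|_{4q}$. By (2.3), $v$ is within $Cs^24^{-n}Z$ of a harmonic function on $B_{8s}(x)$ when $8s\le2^n$.

With overwhelming probability in $2^n$, we therefore have
$$\operatorname{osc}_{B_s(x)}v\le(1-c)\operatorname{osc}_{B_{8s}(x)}v+Cs^24^{-n}Z$$
for all dyadic $s\in[2^{n/2},2^{n-3}]$. Iterate this inequality. On the exceptional event, bound the oscillation by $2Z$ and use Hölder's inequality. ∎

## 4. A first algebraic rate

**Lemma 4.1.** For each tame stationary $F$ there is a constant $\bar F$ such that $\|T_nF-\bar F\|_q\to0$ for all $q$. The map $F\mapsto\bar F$ is linear and positive, and
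$$\overline{S_kF}=\bar F,\qquad|\bar F|\le C\|F\|_{2d}.$$
Moreover, $\bar a\ge\nu I$.

*Proof.* We use the classical mean ergodic argument. A subsequence of $T_nF(0)$ converges weakly in $L^2$. By (3.5), the oscillation of $T_nF$ on any fixed ball tends to zero in every $L^q$. The weak limit is thus translation invariant. Since (A3) implies ergodicity, it is a constant $\bar F$.

By Mazur's lemma, there are convex combinations $F_j$ of $\{T_iF:i\ge j\}$ with $F_j(0)\to\bar F$ in $L^2$. The oscillation bound, (3.1) and interpolation give $\|F_j-\bar F\|_q\to0$ for all $q$.

For fixed $j$, (2.2) gives $\|T_n(F-F_j)\|_q\to0$ as $n\to\infty$. Hence
$$\limsup_n\|T_nF-\bar F\|_q\le C\|F_j-\bar F\|_{2q}.$$
This proves convergence. The listed properties follow from (2.2) and (3.1).

Finally, let $R=2^N$. By Itô's formula and (3.2),
$$R^{-2}\mathbf E_0(e\cdot X_{\tau_{B_R}})^2=2R^{-2}G_{B_R}(e\cdot ae)(0)\to e\cdot\bar ae$$
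in probability. Proposition 3.3(i) gives $\bar a\ge\nu I$. ∎

Section 6 identifies $\bar F$ with $\langle mF\rangle$. If $\bar F=0$, every constant $t$ satisfies $|t|=|\overline{F-t}|\le C\|F-t\|_q$. Therefore
$$\|F\|_q\le C\|F-t\|_q\qquad\text{when }\bar F=0.\tag{4.1}$$

Define $\bar S_n$, $\bar T_{k,n}$ and $\bar T_n$ with $\bar a$ in place of $a$. They are convolutions with even probability kernels having exponential tails at scale $2^n$. If $n-k>d$, the kernel $K$ of $\bar T_{k,n}$ satisfies
$$0\le\hat K(\xi)\le C(1+4^n|\xi|^2)^{-d-1},\qquad \|K\|_\infty\le C2^{-nd},\qquad\|K\|_{H^1}\le C2^{-nd/2}.\tag{4.2}$$
Let $F$ be stationary and $r$-local, $r\ge1$. Apply (2.6), and expand the periodic function $\mathbb EF$ in a Fourier series. This gives
$$\|\bar T_{k,n}F-\langle F\rangle\|_q\le C(r2^{-n})^{d/2}\|F\|_q\qquad(n-k>d).\tag{4.3}$$

From now on, $b=a-\bar a$.

**Lemma 4.2.** For $n\ge k+3$, $0\le j\le n$ and every tame $F$, not necessarily stationary,
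$$\|(S_n-\bar S_n)T_{k,n-1}F\|_q\le C\big(\|T_jb\|_{4q}+2^{j-n}\big)^{\beta/4}\|F\|_{8q}.$$

*Proof.* Let $\delta$ be the quantity in parentheses; note that $2^{-n}\le\delta\le C$. Put
$$\lambda=\min\{\tfrac12,\delta^{1/4}\},\qquad r=\lambda2^n,\qquad v=T_{k,n-1}F,\qquad v'=\chi_r*v .$$
By (3.1) and (3.5),
$$\|(S_n-\bar S_n)(v-v')\|_q\le C\lambda^\beta\|F\|_{8q}.$$

Let $\Psi=4^nD^2\bar S_nv'$ and $H=b:\Psi$. Then $(1-4^n\mathcal L)\bar S_nv'=v'-H$, so $(S_n-\bar S_n)v'=S_nH$. Placing derivatives on the mollifier gives
$$\|\Psi\|_{4q}+2^n\|D\Psi\|_{4q,2^n}\le C\lambda^{-3}\|F\|_{8q}.$$
Decompose
$$S_nH=S_n(1-T_j)H+S_n(\Psi:T_jb)+S_n(T_jH-\Psi:T_jb).$$
In the norm $\|\cdot\|_q$, the three terms are bounded as follows.

- The first is at most $C4^{j-n}\|\Psi\|_{4q}$, by (2.2) and (3.1).
- The second is at most $C\|\Psi\|_{4q}\|T_jb\|_{4q}$.
- The third is at most $C2^j\|D\Psi\|_{2q,2^n}$. This follows from (2.1), because $|T_jH-\Psi:T_jb|(x)\le C\mathbf E_x|\Psi(X_\theta)-\Psi(x)|$.

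The total is at most $C(\lambda^\beta+\lambda^{-3}\delta)\|F\|_{8q}$. ∎

**Proposition 4.3.** There is $\alpha\in(0,1]$ such that, for all $q$, $n\ge k+3$ and tame $F$,
$$\|(S_n-\bar S_n)T_{k,n-1}F\|_q\le C2^{-\alpha n}\|F\|_{8q},\tag{4.4}$$
$$\|T_{k,n}F-\bar T_{k+2,n}T_{k,k+2}F\|_q\le C2^{-\alpha k}\|F\|_{8q}.\tag{4.5}$$

*Proof.* We have the telescoping identity
$$T_{k,n}-\bar T_{k+2,n}T_{k,k+2}=\sum_{i=k+3}^n\bar T_{i,n}(S_i-\bar S_i)T_{k,i-1}.\tag{4.6}$$
So (4.4) implies (4.5). Put $u_n=T_nb$. By Lemma 4.2 with $j=\lfloor n/2\rfloor$, it suffices to prove $\|u_n\|_q\le C2^{-cn}$ with $c$ independent of $q$.

*Gain of integrability.* By (2.4), for each $s\ge1$ the bounded field $u_n$ is uniformly within $4^{-s}$ of a $Cs2^n$-local stationary field $u'$. Apply (2.5) to the average $[u']_{R,x}^{2d}$, and use the first inequality of (3.1). This gives
$$\|u_i\|_q\le C\big(\|u_n\|_{2d}+4^{-s}+(s2^{n-i})^{1/4}\big)\qquad(i>n).\tag{4.7}$$

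*Superlinear improvement.* Let $e_j=\sup_{i\ge j}\|u_i\|_{16d}$, which tends to zero by Lemma 4.1. Suppose $e_j\le2^{-s}$ for an integer $s>d+2$. Put $k=j+s$ and $n=k+s$. Lemma 4.2 and (4.6), applied to $F=u_k$, give
$$\|u_n-\bar T_{k+2,n}u_{k+2}\|_{2d}\le Cs2^{-s(1+\beta/4)}.$$
Localize $u_{k+2}$ as above and apply (4.3). This shows that $\bar T_{k+2,n}u_{k+2}$ is within $Cs^{d/2}4^{-s}$ of a constant in $\|\cdot\|_{2d}$. Since $\overline{u_n}=0$, (4.1) removes the constant. Then (4.7) gives
$$e_{j+10s}\le Cs^{d/2}2^{-s(1+\beta/4)}.$$
For $s\ge s_0$, the right side is at most $2^{-s'}$, where $s'=\lceil(1+\beta/8)s\rceil$.

Start from an index $j_0$ with $e_{j_0}\le2^{-s_0}$ and iterate. The successive values $s_l$ grow geometrically, so the corresponding indices satisfy $j_l\le j_0+Cs_l$. Hence $e_j\le C2^{-cj}$. Finally, (4.7) with $n=s=\lfloor i/2\rfloor$ gives algebraic decay for every $q$, with an exponent independent of $q$. ∎

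## 5. The optimal rate

We use a notation common in random matrix theory. Let $R\ge2$ be a large parameter, on which fields and indices may depend.

- We write $F\prec\Lambda$ if, for all $q$ and $\sigma>0$, $\|F\|_q\le CR^\sigma\Lambda$, uniformly in $R$ and the other indices. The same notation applies to random variables.
- $F$ is *negligible* if $F\prec R^{-s}$ for every $s$.
- A stationary $F$ has *range $L$* if, for every $\sigma>0$, it is the sum of an $R^\sigma L$-local stationary field and a negligible field.

Such bounds multiply, and they pass to maxima of polynomially many terms. By (3.1) and (2.4), $T_{k,n}$ preserves them. It also preserves range $L$ for polynomially bounded fields when $2^n\le L$.

**Proposition 5.1.** Let $-1\le k\le n$ and $2^n\le R$.

(i) If $F\prec1$ is stationary with range $2^k$, then $T_{k,n}F-\bar F\prec2^{(k-n)d/2}$.

(ii) $T_n\mathbf 1_{Q_z}\prec2^{-nd}$.

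*Proof.* In case (i), assume $\bar F=0$ and put $v_n=T_{k,n}F$, $\gamma=d/2$. In case (ii), put $v_n=T_n\mathbf 1_{Q_z}$, $\gamma=d$, $k=-1$. In both cases $v_n\prec1$.

We claim that, if $\Lambda\ge R^{-2d}$ and $i\le n\le(1+\alpha/d)i$, then
$$v_i\prec\Lambda\quad\Longrightarrow\quad v_n\prec2^{(i-n)\gamma}\Lambda.\tag{5.1}$$
If $n-i\le d+2$, this follows from (3.1). Otherwise (4.5) gives
$$v_n-\bar T_{i+2,n}v_{i+2}\prec2^{-\alpha i}\Lambda\le2^{(i-n)d}\Lambda .$$

In case (i), $v_{i+2}\prec\Lambda$ has range $2^{i+2}$. By (4.3), $\bar T_{i+2,n}v_{i+2}$ differs from a constant by $\prec2^{(i-n)d/2}\Lambda$. Then (4.1) removes the constant.

In case (ii), (2.1) gives $v_{i+2}(x)\le Ce^{-c|x-z|/2^i}$, so $\int v_{i+2}\prec2^{id}\Lambda$. Now use the kernel bound $\|K\|_\infty\le C2^{-nd}$. This proves (5.1).

Fix $\sigma>0$ and let $i_0=\max\{k,\lceil\sigma\log_2R\rceil\}$. For $n\le i_0$, the bound $v_n\prec R^{\sigma\gamma}2^{(k-n)\gamma}$ follows from $v_n\prec1$. For large $R$, every larger $n\le\log_2R$ is reached from $i_0$ by a number of applications of (5.1) that is bounded in terms of $\sigma$. So the same bound holds for all $n$. Since $\sigma$ is arbitrary, the proof is complete. ∎

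We next remove the factor $R^\sigma$. For a stationary field $g$, define
$$\mathsf N_q(g)=\inf\Big\{\sum_ir_i^{d/2}\|g^{(i)}\|_q:\ g=\sum_ig^{(i)},\ g^{(i)}\text{ stationary and }r_i\text{-local},\ r_i\ge1\Big\}.$$
By summation, (2.6) and (4.3) hold with $\mathsf N_q(F)$ in place of $r^{d/2}\|F\|_q$.

**Proposition 5.2.** Let $f$ be a source with $\bar f=0$. Put $u_n=T_nf$, $g_{-1}=f$, and $g_k=(S_k-\bar S_k)u_{k-1}$ for $k\ge0$. Then
$$u_n=\sum_{k=-1}^n\bar T_{k,n}g_k,\qquad\sum_{k\ge-1}\langle g_k\rangle=0,\tag{5.2}$$
$$\|g_k\|_q\le C2^{-k(d+\alpha)/2},\qquad\mathsf N_q(g_k)\le C2^{-\alpha k/2},\tag{5.3}$$
$$\|u_n\|_q\le C2^{-nd/2}.\tag{5.4}$$

*Proof.* The first identity follows from $u_k=\bar S_ku_{k-1}+g_k$. The second follows because $\langle u_n\rangle\to0$.

For $k\ge2$, write $g_k=(S_k-\bar S_k)T_{k-3,k-1}u_{k-3}$. Proposition 5.1(i) with $R=2^k$, followed by (4.4), gives
$$\|g_k\|_q\le C2^{-k(d/2+3\alpha/4)}.$$
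By (2.4), $g_k$ is uniformly within $Ce^{-cr/2^k}$ of an $r$-local stationary field. Telescoping these approximations along $r_i=2^{i+k+1}(k+2)^2$, $i\ge0$, gives
$$\mathsf N_q(g_k)\le r_0^{d/2}\|g_k\|_q+C\sum_{i\ge0}r_i^{d/2}e^{-c2^i(k+2)^2}.$$
This proves (5.3).

By (5.2) and (5.3), in the norm $\|\cdot\|_q$,
$$u_n=\sum_{k<n-d}\bar T_{k,n}(g_k-\langle g_k\rangle)+O(2^{-n(d+\alpha)/2}).\tag{5.5}$$
By (4.3), the $k$th term is at most $C2^{-nd/2}2^{-\alpha k/2}$. Summing over $k$ proves (5.4). ∎

**Proof of Theorem 3.** Assume $\bar f=0$, and let $2^{N-1}<L\le2^N$. The resolvent $S=(1-L^2\mathcal L)^{-1}$ satisfies $0\le S\le4S_N$. The resolvent identity gives
$$\phi^L=L^2Su_{N-1}+(1-S)\phi_N,\qquad\phi_N=\sum_{0\le n<N}4^nu_n .$$
For $d\ne4$, the estimate follows from (3.1) and (5.4).

For $d=4$, (5.5) gives
$$\phi_N=\sum_kK_k*(g_k-\langle g_k\rangle)+O(1),$$
where $K_k$ is the kernel of $\sum_{k+d<n<N}4^n\bar T_{k,n}$. By (4.2),
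$$0\le\hat K_k(\xi)\le C\min\{4^N,|\xi|^{-2},|\xi|^{-10}\}.$$
Hence $\|K_k\|_{H^1}^2\le CN$, and the sum of $\hat K_k$ over $2\pi\mathbb Z^4\setminus\{0\}$ is bounded. Now (2.6) and (5.3) give $\|\phi_N\|_q\le C\sqrt N$.

For $d\ge5$, $\phi_N$ converges in every $\|\cdot\|_q$. Since $-\mathcal L\phi_N=f-u_{N-1}$, the limit is the required stationary solution. ∎

## 6. The invariant density

### 6.1 Construction

Stationary fields correspond to measurable functions on $[0,1)^d\times\Omega$. Suppose that sets $E_j$ in this space decrease to a null set. The kernel of $S_0$ is absolutely continuous, so the continuous functions $S_0\mathbf 1_{E_j}$ decrease to zero almost surely. Dini's theorem and dominated convergence give
$$\overline{\mathbf 1_{E_j}}\le C\|S_0\mathbf 1_{E_j}\|_{2d}\to0 .$$
By the Radon–Nikodym theorem, there is a stationary $m\ge0$ with $\langle m\rangle=1$ and $\bar F=\langle mF\rangle$ for bounded stationary $F$. Truncation extends this to tame $F$.

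Let $Y$ be a bounded random variable and $\varphi$ a bounded function of compact support. Form the stationary field
$$F(x,\omega)=\sum_zY(\omega^z)\varphi(x-z).$$
The identity $\overline{S_kF}=\bar F$ becomes $\mathbb E[Y\int mS_k\varphi]=\mathbb E[Y\int m\varphi]$. Using a countable family of $\varphi$, we conclude that almost surely **the measure $m\,dx$ is invariant under every $S_k$**. For Schwartz $\varphi$ we have $S_0(\varphi-\mathcal L\varphi)=\varphi$, and so $\int m\mathcal L\varphi=0$.

For the moments, we identify $m$ as a limiting mass, as in [AFL]. Let $I_n=\int T_n\mathbf 1_{Q_0}$. Then
$$I_n-I_{n-1}=\int(S_n-\bar S_n)T_{n-1}\mathbf 1_{Q_0}.$$
Take $R=2^n$. The integrand is $\prec2^{-n(d+\alpha)}$ by Proposition 5.1(ii) and (4.4), and it is bounded by $Ce^{-c|x|/2^n}$. Thus $I_n-I_{n-1}\prec2^{-\alpha n}$, and $\sup_n\|I_n\|_{L^q}<\infty$.

With $\varphi=\mathbf 1_{Q_0}$ above,
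$$\mathbb E[YI_n]=\langle T_nF\rangle\to\bar F=\mathbb E\Big[Y\int_{Q_0}m\Big].$$
By duality, $\int_{Q_0}m\in L^q$ for every $q$.

### 6.2 Averages

For a deterministic function $\psi$, define the commutator
$$[S_i,\psi]v(x)=S_i(\psi v)(x)-\psi(x)S_iv(x)=\mathbf E_x\big[(\psi(X_\theta)-\psi(x))v(X_\theta)\big],$$
where $\theta=4^i\mathsf e_i$. With $v_i=T_{k,i}F$, telescoping gives
$$T_{k,n}(\psi F)=\psi v_n+\sum_{i=k+1}^nT_{i,n}[S_i,\psi]v_{i-1}.\tag{6.1}$$

**Lemma 6.1.** Let $F\prec1$ be stationary with range $2^k\le R$. Uniformly for $\psi$ in bounded subsets of Schwartz space,
$$\int\psi_R(mF-\bar F)\prec(2^k/R)^{d/2}.$$

*Proof.* The statement holds with exponent $0$ in place of $d/2$, by the moment bound on $m$. Assume that it holds, for all such $F$, with an exponent $\gamma\in[0,d/2]$. We prove it with $\gamma'=\min\{\gamma+1,d/2\}$. Finitely many repetitions then finish the proof.

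*The case $\bar F=0$.* Let $v_i=T_{k,i}F$. By Proposition 5.1, $v_i\prec2^{(k-i)d/2}$. Taylor's formula gives
$$[S_i,\psi_R]v_{i-1}=\sum_{1\le|\mu|\le d}(2^i/R)^{|\mu|}(\partial^\mu\psi)_R\,v_{i,\mu}+\rho_i,$$
where
$$v_{i,\mu}(x)=\frac1{\mu!}\mathbf E_x\big[(2^{-i}(X_\theta-x))^\mu v_{i-1}(X_\theta)\big].$$
By Cauchy–Schwarz and (2.1), $v_{i,\mu}\prec2^{(k-i)d/2}$ and
$$|\rho_i(x)|\le C(2^i/R)^{d+1}R^{-d}(1+|x|/R)^{-d-1}(S_i|v_{i-1}|^2)^{1/2}(x).$$
The field $v_{i,\mu}$ is stationary, and it has range $2^i$ by the stopping argument of (2.4).

Apply the induction hypothesis to $v_{i,\mu}$. Its mean contributes nothing, because $\int\partial^\mu\psi=0$. Integrating (6.1) against the invariant measure $m\,dx$, we obtain
$$\int m\psi_R(F-v_n)\prec\sum_{i=k+1}^n(2^i/R)^{1+\gamma}2^{(k-i)d/2}\qquad(2^n\le R).\tag{6.2}$$
Each summand is at most $(2^k/R)^{\gamma'}$. Choose $2^n\in(R/2,R]$. Then $\int m\psi_Rv_n\prec(2^k/R)^{d/2}$, which proves this case.

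*The case $F=1$.* We use the heat-semigroup identity of [HM]. Let $P_t=e^{t\bar a:D^2}$. Since $\int m\mathcal L\varphi=0$ for Schwartz $\varphi$,
$$\frac d{dt}\int mP_t\psi_R=-\int m\,b:D^2P_t\psi_R .$$
By the mean ergodic theorem, $\int mP_t\psi_R\to\int\psi$ in $L^1$ as $t\to\infty$. Integrate in time and cut at the times $(4^j-1)R^2$. This gives
$$\int\psi_R(m-1)=\sum_{j\ge0}\int m\,b:(\Psi^j)_{2^jR},\tag{6.3}$$
where
$$\widehat{\Psi^j}(\xi)=-\xi\otimes\xi\;\hat\psi(2^{-j}\xi)\int_{1-4^{-j}}^{4-4^{-j}}e^{-s\,\xi\cdot\bar a\xi}\,ds .$$
The $\Psi^j$ form a bounded set in Schwartz space. Apply the centered case to $b$, with large parameter $2^jR$. The $j$th term of (6.3) then has $L^q$ norm at most $C(2^jR)^{\sigma-\gamma'}$ for every $\sigma>0$. Hence the sum is $\prec R^{-\gamma'}$.

The general case follows by writing $F=(F-\bar F)+\bar F$. ∎

### 6.3 Proof of Theorem 2

Let $f$ be a source with $\bar f=0$, and keep the notation of Proposition 5.2. Put
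$$W_f=\sum_{k\ge-1}g_k .$$
Then $\langle W_f\rangle=0$ and $\mathsf N_q(W_f)<\infty$. We claim that, for some $\delta>0$,
$$\int\psi_R(mf-W_f)\prec R^{-d/2-\delta},\tag{6.4}$$
uniformly for $\psi$ in bounded subsets of Schwartz space.

Choose $\delta$ so small that $(1-\delta)(d+\min\{\alpha,\beta\})\ge d+2\delta$. Choose $n$ with $2^n\le R^{1-\delta}<2^{n+1}$. We make three replacements.

*From $mf$ to $mu_n$.* Use (6.2) with $\gamma=d/2$ and $k=-1$. It gives $\int m\psi_R(f-u_n)\prec R^{-d/2-\delta}$.

*From $mu_n$ to $u_n$.* Put $r=2^{n/2}$. Applying (3.5) to $u_n=T_{n-2,n}u_{n-2}$ gives
$$u_n-\chi_r*u_n\prec2^{-n(d+\beta)/2}.$$
For the mollified part,
$$\int(m-1)\psi_R\,(\chi_r*u_n)=\int u_n(y)\Big[\int(m-1)\psi_R\,\chi_r(\cdot-y)\Big]dy .$$
The test function in brackets equals $R^{-d}(1+|y|/R)^{-d-1}\varphi_r(\cdot-z)$, where $z\in\mathbb Z^d$ and $\varphi$ lies in a bounded subset of Schwartz space. By Lemma 6.1 at scale $r$, the whole integral is $\prec2^{-nd/2}r^{-d/2}$. Both errors are $\prec R^{-d/2-\delta}$.

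*From $u_n$ to $W_f$.* For stationary $g$ and Schwartz $K$, (2.6) and the Fourier series of $\mathbb Eg$ give
$$\Big\|\int K(g-\langle g\rangle)\Big\|_{L^q}\le C\mathsf N_q(g)\Big(\|K\|_{L^2(\mathbb R^d)}+\sum_{\xi\in2\pi\mathbb Z^d\setminus\{0\}}|\hat K(\xi)|\Big).\tag{6.5}$$
By (5.2),
$$\int\psi_R(u_n-W_f)=\sum_{k\le n}\int(\bar T_{k,n}\psi_R-\psi_R)g_k-\sum_{k>n}\int\psi_Rg_k .$$
The function $\bar T_{k,n}\psi_R-\psi_R$ has integral zero. Its Fourier transform is bounded by $C4^n|\xi|^2|\hat\psi(R\xi)|$. So (6.5) and (5.3) bound the first sum by $CR^{-d/2-2\delta}$. The second sum is $O(2^{-n(d+\alpha)/2})$ by (5.3). This proves (6.4).

**The rate.** By (6.4) and (6.5), $\|\int\psi_Rmf\|_{L^q}\le CR^{-d/2}$ when $\bar f=0$. Inserting this in (6.3) gives the same bound for $m-1$. For general $f$, write $mf-\bar f=m(f-\bar f)+\bar f(m-1)$.

**The Gaussian limit.** Let $g$ be a source, possibly vector-valued. The central limit theorem for finitely dependent stationary fields shows that $R^{d/2}\int\psi_R(g-\langle g\rangle)$ converges, jointly in $\psi$, to white noise with covariance
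$$\sum_z\operatorname{Cov}\Big(\int_{Q_0}g,\int_{Q_z}g\Big).$$
The proof of Proposition 5.2 exhibits $W_{f-\bar f}$ as a limit of sources in the norm $\mathsf N_q$. By (6.5), this approximation is uniform in $R$ after multiplication by $R^{d/2}$. So the covariances converge, and the joint Gaussian limit holds for the fields $W_{f-\bar f}$. With (6.4), this gives the first limit in Theorem 2.

For the second limit, the terms $j\ge J$ of (6.3) contribute $O((2^JR)^{-d/2})$ in $L^q$. The terms $j<J$ test $mb$ against the rescaling of the fixed Schwartz function $\sum_{j<J}(\Psi^j)_{2^j}$. By Plancherel's theorem, this function converges in $L^2(\mathbb R^d)$ to the matrix $-(\Pi_{il}\psi)_{i,l}$. Let $R\to\infty$ and then $J\to\infty$. ∎

## 7. The Dirichlet problem

Let $[\psi]_\eta$ denote the Hölder seminorm. By Cauchy–Schwarz,
$$|[S_i,\psi]v|\le C[\psi]_\eta2^{i\eta}(S_i|v|^2)^{1/2}.$$
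Therefore (6.1) and (3.1) give
$$\|T_{k,n}(\psi F)-\psi T_{k,n}F\|_q\le C[\psi]_\eta\sum_{i=k+1}^n2^{i\eta}\|T_{k,i-1}F\|_{4q}.\tag{7.1}$$

**Lemma 7.1.** Let $f$ be a source with $\bar f=0$. For deterministic $\psi$, $0<\eta\le1$ and $n\ge-1$,
$$\|T_n(\psi f)\|_q\le C\big(2^{-n}\|\psi\|_\infty+[\psi]_\eta\big).$$

*Proof.* If $\eta<d/2$, this follows from (7.1) and (5.4). The remaining case is $d=2$, $\eta=1$. Put $\lambda=[\psi]_1$. The same two estimates give
$$\|T_n(\psi f)\|_q\le C\big(2^{-n}\|\psi\|_\infty+(n+2)\lambda\big),\tag{7.2}$$
and we must remove the factor $n+2$.

As in (5.2), $T_n(\psi f)=\sum_{k\le n}\bar T_{k,n}\Gamma_k$, where $\Gamma_{-1}=\psi f$ and $\Gamma_k=(S_k-\bar S_k)T_{k-1}(\psi f)$. We claim that
$$\|\Gamma_k-\psi g_k\|_q\le C\lambda(k+2)^22^{-\alpha k}.\tag{7.3}$$
For $k\le1$ this follows from (2.1). For $k\ge2$, fix $x_0$ and note that
$$\Gamma_k-\psi(x_0)g_k=(S_k-\bar S_k)T_{k-1}\big((\psi-\psi(x_0))f\big).$$
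Let $\tilde\psi$ be $\psi-\psi(x_0)$ truncated at the levels $\pm\lambda k^22^k$. By the exponential tails of the kernels, replacing $\psi-\psi(x_0)$ with $\tilde\psi$ changes the right side on $B_1(x_0)$ by at most $C\lambda2^ke^{-ck^2}$.

By (7.2), $\|T_{k-3}(\tilde\psi f)\|_{8q}\le C\lambda k^2$. So (4.4) bounds the truncated term by $C\lambda k^22^{-\alpha k}$. Finally, $|\psi-\psi(x_0)||g_k|\le\lambda|g_k|$ on $B_1(x_0)$. This proves (7.3).

The errors in (7.3) sum to $O(\lambda)$. It remains to bound $\sum_{k\le n}\bar T_{k,n}(\psi g_k)$. By (5.3), the terms $k\ge n-d$ contribute $O(2^{-n}\|\psi\|_\infty)$. For $k<n-d$, let $K$ be the kernel of $\bar T_{k,n}$ and split $g_k$ into three parts.

- The part $g_k-\mathbb Eg_k$ contributes at most $C2^{-n}\|\psi\|_\infty\mathsf N_q(g_k)$, by (2.6) and (4.2).
- The part $\mathbb Eg_k-\langle g_k\rangle$ is periodic with mean zero. Use Poincaré's inequality on each cube and the bound $\int|DK|\le C2^{-n}$. This part contributes at most $C(2^{-n}\|\psi\|_\infty+\lambda)\|g_k\|_q$.
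- The constant part contributes $\langle g_k\rangle\bar T_{k,n}\psi$, and $|\bar T_{k,n}\psi-\bar T_n\psi|\le C2^k\lambda$.

The first two bounds are summable in $k$. For the third, (5.2) and (5.3) give
$$\sum_k2^k|\langle g_k\rangle|<\infty,\qquad\Big|\sum_{k<n-d}\langle g_k\rangle\Big|\le C2^{-n}.$$
The lemma follows. ∎

**Proof of Theorem 1(a).** Let $V=U/\varepsilon$. Choose $R=2^N\ge2$ comparable to $1/\varepsilon$, with $V\subset B_R$. Put $\psi=D^2u(\varepsilon\,\cdot)$, so that $\|\psi\|_\infty\le C$ and $[\psi]_\eta\le CR^{-\eta}$. Multiplying the equation by $h$ gives
$$(u_\varepsilon-u)(\varepsilon x)=\varepsilon^2G_V(f:\psi)(x),\tag{7.4}$$
where $f=a-\bar a$ in the first case and $f=a-h\bar A$ in the second. In both cases $f$ is a source with $\bar f=0$.

By (3.2) and Lemma 7.1, the $L^q$ norm of the supremum of (7.4) is at most
$$C\sum_{n\le N}2^{-3(N-n)/2}(2^{-n}+R^{-\eta})\le CR^{-\eta}.$$
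∎

**Proof of Theorem 1(b).** We have $p>1$, and $\int_{Q_0}m$ has all moments. Hölder's inequality therefore gives $\bar h<\infty$ and
$$\langle mh\mathbf 1_{h>t}\rangle\le Ct^{1-p+\sigma}\qquad(t\ge1/2,\ \sigma>0).\tag{7.5}$$
Formula (7.4) holds with $f=b-(h-\bar h)\bar A$. The term $b$ is handled as in part (a). So it suffices to estimate $R^{-2}G_V(\psi(h-\bar h))$ for a scalar $\psi$ with the same bounds as above.

Put $s_*=\min\{\eta,2-d/p\}$. Fix $s'\in(s,s_*)$ and let $t_*=R^{2-s'}$. Decompose $h=\sum_th_t$ over $t=1,2,4,\dots$, where
$$h_1=h\mathbf 1_{h\le1},\qquad h_t=h\mathbf 1_{t/2<h\le t}\quad(t\ge2).$$

*Levels $t\le t_*$.* Let $f_t=h_t-\bar h_t$, and choose $l$ with $2^l\le t^{p/d}<2^{l+1}$. The relation $\prec$ is unchanged when $R$ is replaced by a fixed power. Hence Proposition 5.1 applies at all the scales below.

The probability that $h_t$ does not vanish on a given cube is at most $C2^{-ld}$. By (A3), the number of such cubes in a ball of radius $R^\sigma2^l$ has every $L^q$ norm bounded by $CR^{\sigma d}$. Proposition 5.1(ii) and (2.1) then give $T_nh_t\prec t2^{-nd}$ for $n\le l$. In particular, $\bar h_t=\overline{T_lh_t}\prec t2^{-ld}$. Thus
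$$T_n|f_t|\prec t2^{-nd}\qquad(n\le l).\tag{7.6}$$

Now let $l<n\le N$. By (7.6) and (2.1),
$$T_l(\psi f_t)-\psi T_lf_t\prec(2^l/R)^\eta\,t2^{-ld}.$$
The field $T_lf_t\prec t2^{-ld}$ has range $2^l$, and $\overline{T_lf_t}=0$. Applying Proposition 5.1(i) and (7.1) to it gives
$$T_n(\psi f_t)\prec t2^{-ld}\,2^{(l-n)\eta}\le C2^{-ns_*}.$$
The last inequality uses $t2^{-ld}\le C2^{-l(d-d/p)}\le C2^{-ls_*}$.

Together with (7.6), this shows that $T_n(\psi f_t)\prec t4^{-n}+2^{-ns_*}$ for all $n\le N$. Apply (3.2) with $q$ arbitrarily large, and sum over the $O(\log R)$ levels:
$$R^{-2}\sup_V\Big|G_V\Big(\psi\sum_{t\le t_*}f_t\Big)\Big|\prec t_*R^{-2}+R^{-s_*}\le2R^{-s'}.$$

*Levels $t>t_*$.* All these $h_t$ vanish on $V$, outside an event of probability at most $CR^dt_*^{-p}=CR^{d-p(2-s')}$. Since $t_*\ge R^{d/p}$, (7.5) gives
$$\sum_{t>t_*}\bar h_t\prec R^{-(d-d/p)}\le R^{-s_*}.$$

By Markov's inequality, the error exceeds $\varepsilon^s$ with probability at most $C\varepsilon^{p(2-s')-d}$. Take $s'$ close to $s$. ∎

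## 8. Sharpness: proof of Proposition 4

Take $U=B_1$. Polynomial data are understood to be cut off outside $U$ and normalized. Let $\xi_z$ be independent symmetric signs. Let $\varphi\in C_c^\infty(B_{1/2})$ be nonzero with $0\le\varphi\le1$, and put
$$Y=\sum_z\xi_z\varphi(\cdot-z).$$

**(a)** For a small $t>0$, set
$$v=(\partial_2Y,-\partial_1Y,0,\dots,0),\qquad a=I/d+t(Dv+Dv^{\mathsf T}),\qquad\zeta=\partial_ja_{1j}=t\Delta v_1\not\equiv0 .$$
Since $\operatorname{div}v=0$, we have $\operatorname{tr}a=1$ and $\partial_i\partial_ja_{ij}=0$. For a stationary $F$ with bounded derivatives, integration by parts gives $\langle\mathcal LS_nF\rangle=0$. Hence $\bar F=\langle F\rangle$.

Let $h^\pm=1\pm\mathcal L\zeta$ and $A^\pm=a/h^\pm$. Both fields are smooth and uniformly elliptic, and both have effective matrix $I/d$. Let $u=d\,x_1^3/6$, so that $g=x_1$, and let $u_\varepsilon^\pm$ be the corresponding solutions. The function
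$$w=u^+_\varepsilon-u^-_\varepsilon-2\varepsilon^2x_1\zeta(x/\varepsilon)$$
is $O(\varepsilon^2)$ on $\partial U$ and satisfies
$$-a(x/\varepsilon):D^2w=4\varepsilon F(x/\varepsilon),\qquad F=a_{1j}\partial_j\zeta .$$
Here $\bar F=-\langle\zeta^2\rangle$. By (3.2) and Lemma 4.1,
$$\varepsilon^{-1}(u_\varepsilon^+-u_\varepsilon^-)(0)\to-2\langle\zeta^2\rangle\ne0$$
in probability. So for at least one sign, the error is not $o(\varepsilon)$.

**(b)** Fix $p'>p$. Take a unit-intensity Poisson process $(x_i)$ with independent marks $t_i\ge1$ satisfying $\mathbb P(t_i>t)=t^{-p'}$. Define $A=I/(dh)$, where
$$1/h(x)=\min\Big\{1,\ \min_i\big(t_i^{-1}+\operatorname{dist}(x,B_1(x_i))\big)\Big\}.$$
This field is uniformly Lipschitz, satisfies (A1)–(A3), and has $\mathbb E\sup_{Q_0}h^p<\infty$.

With $g=1$, the equation is $\Delta u_\varepsilon=d\,h(x/\varepsilon)$. Suppose $|x_i|<1/(2\varepsilon)$. Testing against a bump function in $B_\varepsilon(\varepsilon x_i)$ gives, for any fixed $u\in C^2(\overline U)$,
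$$\sup_U|u_\varepsilon-u|\ge c\varepsilon^2(t_i-C).$$
Hence, for $s<2$ and small $\varepsilon$,
$$\mathbb P\big(\sup_U|u_\varepsilon-u|>\varepsilon^s\big)\ge1-\exp\big(-c\,\varepsilon^{p'(2-s)-d}\big).$$
Taking $p'$ close to $p$ shows that neither exponent in Theorem 1(b) can be increased. If $p<p'<d/2$, the right side tends to $1$ for some $s<0$. This proves the divergence.

**(c)** Take $A=I/(dh)$ with $h=2+Y$, and $f=h$. Then $a=I/d$ and $m=1$. Both $\int\psi_R(f-\bar f)$ and $\phi^L(0)$ are weighted sums of the $\xi_z$.

For $\psi\ne0$ and large $R$, the first has variance comparable to $R^{-d}$. The Green function of $L^{-2}-\Delta/d$ is at least $c(1+|x|)^{2-d}$ on $B_L$. So the second has variance at least $c\sum_{|z|\le L/2}(1+|z|)^{4-2d}$. These lower bounds match Theorems 2 and 3. ∎
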